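# On the exceptional set in Erdős' conjecture on close divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R(x)$ be the number of integers $n\le x$ without two divisors $d,d'$ such that $d<d'\le 2d$. Erdős conjectured, and Maier and Tenenbaum proved, that $R(x)=o(x)$. The best upper bound on record is $x\,\mathrm e^{-c\sqrt{\log\log x}}$. We show that
$$R(x)\asymp \frac{x}{(\log x)^{\beta}(\log\log x)^{3/2}},\qquad \beta:=1-\frac{1+\log\log 3}{\log 3}\approx 0.00415,$$
and determine the order of magnitude uniformly when $2$ is replaced by any ratio up to $\sqrt x$. The same exponents govern the probability of distinct subset sums in the Bernoulli model of the Dickman distribution, and the corresponding problem for random permutations.

**2020 Mathematics Subject Classification:** primary 11N25; secondary 11K65, 60C05, 60G50.

## 1. Introduction and statement of results

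For $n\ge2$, let $E(n)$ be the least value of $\log(d'/d)$ over all divisors $d<d'$ of $n$, and put $E(1):=\infty$. Define
$$R(x,\eta):=|\{n\le x: E(n)>\eta\}|,\qquad R(x):=R(x,\log 2).$$
We write $\log_2$ for $\log\log$.

For squarefree $n$, the quantity $E(n)$ is the least gap between subset sums of the numbers $\log p$ $(p\mid n)$. The same question arises in two related settings.

- In a random permutation, the subset sums of the cycle lengths are the sizes of the invariant sets.
- Let $Z_k$ $(k\ge1)$ be independent Bernoulli variables with $\mathbb P(Z_k=1)=1/k$, and let $A_n:=\{k\le n:Z_k=1\}$. The sum of the elements of $A_n$, divided by $n$, converges to the Dickman distribution, and La Bretèche & Tenenbaum [1] obtained a sharp local limit theorem for it. Ford, Green & Koukoulopoulos [6] used coincidences among the subset sums of $A_n$ to model close divisors.

Erdős [2] conjectured in 1948 that $R(x)=o(x)$. This was proved by Maier & Tenenbaum [11]. Their work and that of Erdős & Hall [3] show that $E(n)=(\log n)^{1-\log3+o(1)}$ for almost all $n$. See [13] for refinements, and [6], [7], [12] for typical integers with several close divisors.

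Much less is known about the exceptional set. Stef [14] proved that, for some $c>0$,
$$\frac{x}{(\log x)^{\beta+o(1)}}\ll R(x)\ll x\,\mathrm e^{-c\sqrt{\log_2x}},\qquad \beta:=1-\frac{1+\log_23}{\log 3}.\tag{1.1}$$
These are the bounds recorded in Tenenbaum's survey [15], and we know of no later improvement. The upper bound does not save any power of $\log x$.

We determine the exact order. Put $Q(\lambda):=\lambda\log\lambda-\lambda+1$, so that $\beta=Q(1/\log3)$.

**Theorem 1.1.** *For large $x$, we have*
$$R(x)\asymp\frac{x}{(\log x)^\beta(\log_2x)^{3/2}}.\tag{1.2}$$
*More generally, uniformly for $(\log x)^{1-\log 3}\le\eta\le1$, we have*
$$R(x,\eta)\asymp\frac{x\log(\mathrm e/\eta)}{(\log x)^{Q(\lambda)}\,(\log_2x)\,\{1+(1-\lambda)\sqrt{\log_2x}\}},\qquad \lambda:=\frac{\log\{(\log x)/\eta\}}{(\log 3)\log_2x},\tag{1.3}$$
*and, uniformly for $1\le\eta\le\frac12\log x$,*
$$R(x,\eta)\asymp\frac{x}{\eta\,w^{\beta}(\log w)^{3/2}},\qquad w:=\frac{\log x}{\eta}.\tag{1.4}$$

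For smaller $\eta$, monotonicity gives $R(x,\eta)\asymp x$. Estimate (1.2) is a special case of (1.3). It also holds if the condition $d'\le2d$ is replaced by $d'<2d$. Taking $\eta=1$, we obtain the same order for the number of $n\le x$ at which the Erdős–Hooley function $\Delta(n)$ equals $1$. We do not obtain an asymptotic formula.

Our second result concerns the two models.

**Theorem 1.2.** *For $n\ge2$, each of the following events has probability $\asymp n^{-\beta}(\log n)^{-3/2}$:*

*(i) the subset sums of $A_n$ are all distinct;*

*(ii) a uniform random permutation of $n$ points has no two distinct invariant sets of the same cardinality.*

The lower bounds follow the pattern of Ford's work [4] on integers with a divisor in a given interval. They come from integers whose $j$th smallest prime factor exceeds about $\exp(\eta3^j)$ for every $j$.

The difficulty lies in the upper bounds. An integer with more prime factors might still avoid close divisors because its ratios $d'/d$ cluster together. As in [11], we insert primes one at a time and control the set of ratios through a quadratic mean. The new point is that, after a Gaussian randomization of the order of insertion, the expected clustering and the chance of creating a close pair can be compared with explicit constants. The second effect prevails: this is Lemma 2.2.

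## 2. Proof of Theorem 1.1

### 2.1. Reduction to a Poisson model

Until §2.6, we assume $\eta\le 1$ and put
$$\kappa:=\log3,\qquad T:=\log_2x,\qquad \xi:=\log(1/\eta)\in[0,(\kappa-1)T].$$
Let $t_1<t_2<\cdots$ be the points of a Poisson process of unit rate on $]0,\infty[$, with counting function $N_t$. Define
$$\Phi(T,\xi):=\frac{\xi+1}{T}\,\mathbb P\Big(N_T\le\frac{T+\xi}{\kappa}\Big).$$
By Stirling's formula, (1.3) is equivalent to $R(x,\eta)\asymp x\Phi(T,\xi)$, and $\Phi(T,0)\asymp \mathrm e^{-\beta T}T^{-3/2}$.

Call a finite multiset of real numbers *$\eta$-free* if $|\sum_a\varepsilon_aa|>\eta$ for every non-zero choice of coefficients $\varepsilon_a\in\{-1,0,1\}$. Such a multiset has no repeated element. For squarefree $m$, we have $E(m)>\eta$ if and only if $\{\log p:p\mid m\}$ is $\eta$-free.

Let $p(t)$ be the least prime such that $\sum_{p\le p(t)}1/p\ge t$, so that $\log p(t)\asymp \mathrm e^t$. Consider the multiset
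$$\mathcal A(\tau):=\{\log p(t_j):t_j\le\tau\},$$
and put $T^*:=\sum_{p\le x}1/p=T+O(1)$. In $\mathcal A(T^*)$, the numbers $\log p$ $(p\le x)$ have independent Poisson multiplicities with means $1/p$. For squarefree $m$,
$$\mathbb P\big(\mathcal A(\tau)=\{\log p:p\mid m\}\big)\le \mathrm e^{-\tau}/m,$$
with equality if $\tau=T^*$ and $m\le x$.

The set $\mathcal D:=\{n:E(n)>\eta\}$ contains all divisors of its elements. Writing $\log x=\log(x/n)+\sum_{d\mid n}\Lambda(d)$ and using Chebyshev's bound, we get
$$R(x,\eta)\log x\le\sum_{m\le x,\ m\in\mathcal D}\Big\{\log\frac xm+\psi\Big(\frac xm\Big)\Big\}\ll x\sum_{m\le x,\ m\in\mathcal D}\frac{\mu(m)^2}m.$$
In the last step, we have factored each $m$ as a square times a squarefree integer. Hence
$$R(x,\eta)\ll x\,\mathbb P\big(\mathcal A(T^*)\text{ is $\eta$-free}\big).\tag{2.1}$$
Conversely, if $m\in\mathcal D$, $m\le x^{1/3}$ and $\sqrt x<p\le x/m$, then $mp\in\mathcal D$. So, for $\tau=T+O(1)$,
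$$R(x,\eta)\gg x\,\mathbb P\Big(\mathcal A(\tau)\text{ is $\eta$-free},\ \sum_{a\in\mathcal A(\tau)}a\le\tfrac13\log x\Big).\tag{2.2}$$

We shall often use Harris' inequality for Poisson processes [10; th. 20.4]. It states that two functionals which both decrease when points are added are positively correlated, while an increasing and a decreasing functional are negatively correlated. Being $\eta$-free is a decreasing property.

### 2.2. A random walk

Put $W_t:=t-\kappa N_t$, $M_\tau:=\inf_{0\le t\le\tau}W_t$, and
$$U(\tau,s):=\mathbb E\min\big(1,\mathrm e^{(s+M_\tau)/10}\big)\qquad(\tau\ge0,\ s\in\mathbb R).$$
This function is non-increasing in $\tau$ and non-decreasing in $s$. For $h\ge0$, we have
$$U(\tau,s+h)\le \mathrm e^{h/10}U(\tau,s),\qquad U(\tau,s)\le \mathrm e^hU(\tau+h,s).\tag{2.3}$$
The second inequality follows on restricting to the event $t_1>h$. Conditioning on $t_1$ yields
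$$U(\tau,s)=\mathrm e^{-\tau}+\int_0^\tau \mathrm e^{-h}U(\tau-h,s+h-\kappa)\,\mathrm dh\qquad(s\ge0).\tag{2.4}$$

**Lemma 2.1.** *There is an absolute constant $C$ such that, for large $T$ and $0\le\xi\le T$,*
$$U(T,\xi)\ll\Phi(T,\xi)\ll\mathbb P\Big(\sum_{j\le N_T}3^j\mathrm e^{-t_j}\le C\mathrm e^\xi\Big).$$

*Proof.* Suppose $s\ge0$ and $r:=s+T-\kappa k\ge0$. Given $N_T=k$, the probability that $s+M_T\ge0$ equals
$$B_k(s,r):=\mathbb P\big((1-u_j)s+u_jr\ge\kappa(j-ku_j)\ \text{ for }1\le j\le k\big),$$
where $u_1\le\dots\le u_k$ are uniform order statistics on $[0,1]$. This is non-decreasing in $s$ and in $r$. In this notation, Ford's theorem [5; th. 1] states that
$$B_k(s,r)=1-\mathrm e^{-2sr/(\kappa^2k)}+O\Big(\frac{s+r}k\Big)$$
uniformly for $k\ge1$ and $s,r,T>0$. Therefore
$$B_k(s,r)\ll\frac{(s+1)(r+1)}{k+1}.\tag{2.5}$$
Moreover, for a suitable constant $C_0$,
$$B_k(s,r)\gg\min(1,sr/k)\qquad(s,r\ge C_0,\ k\ge C_0^2),\tag{2.6}$$
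since monotonicity reduces this to the case $sr\le k$.

Let $k_0:=\lfloor(T+\xi)/\kappa\rfloor$ and $\pi_k:=\mathrm e^{-T}T^k/k!$. Then $\pi_{k_0+l}\le\kappa^l\pi_{k_0}$ for $l\ge0$. Put
$$\theta:=(\log\kappa)/\kappa=0.0856\ldots<\tfrac1{10}.$$
We claim that
$$\mathbb P(\xi+i+M_T\ge0)\ll(i+1)^5\mathrm e^{\theta i}\Phi(T,\xi)\qquad(i=0,1,2,\dots).\tag{2.7}$$
The event forces $N_T\le k_0+1+i/\kappa$. Its probability is thus $\ll(i+1)\mathrm e^{\theta i}\mathbb P(N_T\le k_0)$, which suffices if $\xi>T/20$. If $\xi\le T/20$, we also have $\pi_{k_0-l}\le(0.96)^l\pi_{k_0}$. By (2.5), the conditional probability of the event given $N_T=k_0\pm l$ is $\ll(\xi+1)(i+1)^2(l+1)^2/T$. Summing over $l$ proves (2.7). Multiplying (2.7) by $\mathrm e^{-(i-1)/10}$ and summing over $i$, we obtain the first estimate of the lemma.

For the second, let $\Sigma$ denote the sum in the statement. Since $\Sigma$ decreases when points are deleted, $\mathbb P(\Sigma\le C\mathrm e^\xi\mid N_T=k)$ is non-increasing in $k$. It therefore suffices to show that this probability is $\gg(\xi+1)/T$ for $k=k_0$.

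Condition on $N_T=k=k_0\asymp T$ and take $s:=\xi+C_0$, so that $C_0\le r\ll1$. Put $z_j:=s+t_j-\kappa j$, and let $\mathcal B$ be the event that all $z_j$ are non-negative. By (2.6), we have $\mathbb P(\mathcal B)\gg(\xi+1)/T$.

By Stirling's formula, the density of $t_j$ is $\ll\sqrt{k/\{j(k-j+1)\}}$. Given $z_j=z\ge0$, the event $\mathcal B$ has probability $B_{j-1}(s,z+\kappa)B_{k-j}(z,r)$. As $\Sigma=\mathrm e^s\sum_j \mathrm e^{-z_j}$, we deduce from (2.5) that
$$\mathrm e^{-s}\,\mathbb E(\Sigma\mathbf 1_{\mathcal B})\ll\sum_{1\le j\le k}\frac{(s+1)\sqrt k}{\{j(k-j+1)\}^{3/2}}\int_0^\infty(z+1)^2\mathrm e^{-z}\,\mathrm dz\ll\frac{\xi+1}T.$$
Markov's inequality, applied conditionally on $\mathcal B$, completes the proof. ∎

### 2.3. The main lemma

We treat two cases together. In the *real case*, $\bar a:=a$. In the *integral case*, $\bar a$ is the integer nearest to $a$, and all densities are assumed constant on each interval $]k-\frac12,k+\frac12[$ $(k\in\mathbb Z)$.

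Let $y_0\ge100$, and let $f_0$ be a bounded probability density on $\mathbb R$ with compact support. Let $G_1,G_2,\dots$ be independent standard normal variables, independent of the $t_j$. Define
$$y_j:=y_0\mathrm e^{t_j},\qquad a_j:=y_jG_j,$$
$$f_j(z):=\tfrac13\{f_{j-1}(z-\bar a_j)+f_{j-1}(z)+f_{j-1}(z+\bar a_j)\}.$$

**Lemma 2.2.** *Let $K:=3/40$, $v:=y_0^{-2}\int z^2f_0(z)\,\mathrm dz$, and $X\ge\max(\frac1{10},\,y_0\|f_0\|_2^2)$. Then, for all $\tau\ge0$,*
$$\mathbb P\big(f_{j-1}(a_j)=0\ \text{ for }1\le j\le N_\tau\big)\le\Big(1+\frac{Kv}X\Big)U\big(\tau,\log(10X)\big).$$

*Proof.* We prove the inequality, for all admissible data, with the extra condition $N_\tau\le I$ on the left, by induction on $I$. Letting $I\to\infty$ then gives the result. Put $s:=\log(10X)\ge0$. The case $I=0$ follows from (2.4).

For the inductive step, condition on $t_1=h\le\tau$ and write
$$y:=y_0\mathrm e^h,\qquad X_1:=X\mathrm e^h,\qquad v_1:=v\mathrm e^{-2h},\qquad \varphi(h):=U(\tau-h,s+h-\kappa).$$
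The variable $a:=a_1$ has density $g(z)=(g_0/y)\,\mathrm e^{-z^2/(2y^2)}$, where $g_0:=1/\sqrt{2\pi}$.

We first bound the probability of failure at this step from below. The inequalities of Cauchy–Schwarz and Jensen give
$$\mathbb P\big(f_0(a)>0\big)\ge\frac{\big(\int f_0\sqrt g\big)^2}{\|f_0\|_2^2}\ge\frac{g_0\mathrm e^{-v_1/2}}{X_1}\ge\frac{0.29-Kv_1}{X_1}.\tag{2.8}$$
The last step uses the tangent inequality $\mathrm e^{-z}\ge(2-z)/\mathrm e$.

Next we bound the overlap. With $\gamma(b):=\int f_0(z)f_0(z+b)\,\mathrm dz$, we have
$$\|f_1\|_2^2=\tfrac19\big\{3\|f_0\|_2^2+4\gamma(\bar a)+2\gamma(2\bar a)\big\}.$$
Hence admissible parameters for the pair $(y,f_1)$ are
$$X':=\tfrac13(X_1+Y),\qquad v':=v_1+\frac{2\bar a^2}{3y^2},$$
where
$$Y:=\tfrac13y\{4\gamma(\bar a)+2\gamma(2\bar a)\}+\tfrac3{10}.$$
In both cases, $\int\gamma(\bar z)\,\mathrm dz=1$ and $\int\gamma(2\bar z)\,\mathrm dz\le1$. Since $g\le g_0/y$ and $\mathbb E\bar a^2\le(y+\frac12)^2$, it follows that
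$$\mathbb EY\le2g_0+\tfrac3{10}<1.1,\qquad \mathbb Ev'\le v_1+0.68.\tag{2.9}$$

Now $\log(10X')=s+h-\kappa+\log(1+Y/X_1)$. By the induction hypothesis and (2.3), the conditional probability of success at all later steps is at most
$$\varphi(h)\Big(1+\frac Y{X_1}\Big)^{1/10}\Big(1+\frac{3Kv'}{X_1+Y}\Big)\le\varphi(h)\Big\{1+\frac{Y/10+3Kv'}{X_1}\Big\}.$$
Multiply by the indicator of $f_0(a)=0$ and average over $a$. By (2.8) and (2.9), the result is at most
$$\varphi(h)\Big\{1+\frac{-0.29+0.11+0.153+4Kv_1}{X_1}\Big\}\le\varphi(h)\Big\{1+\frac{4Kv}X\mathrm e^{-3h}\Big\}.$$

Set $\varphi(h):=1$ for $h>\tau$. Then $\varphi$ is non-decreasing, and $\int_0^\infty \mathrm e^{-h}\varphi(h)\,\mathrm dh=U(\tau,s)$ by (2.4). Chebyshev's inequality for oppositely monotone functions yields
$$\int_0^\infty \mathrm e^{-h}\varphi(h)\,\mathrm e^{-3h}\,\mathrm dh\le\tfrac14U(\tau,s).$$
Averaging over $t_1$, we obtain the bound $(1+Kv/X)U(\tau,s)$, as required. ∎

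The reason for the Gaussian weights is that they preserve the logarithmic intensity. Indeed, for $D>y_0$, the multiset
$$\mathcal G:=\{|a_j|:y_j\le D\}$$
is a Poisson process of intensity at most $\mathrm da/a$. The expected number of its points outside $]y_0,D]$ is
$$\int_{y_0}^D\big\{\mathbb P(|G_1|\le y_0/y)+\mathbb P(|G_1|>D/y)\big\}\frac{\mathrm dy}y\le2.\tag{2.10}$$

### 2.4. The upper bound

Let $L$ be a large absolute integer. Put
$$b:=\lfloor\log(\xi+1)\rfloor,\qquad b_0:=\max(0,b-L),\qquad b_1:=b+L.$$
Thus $b_1-b_0\le2L$, and $\xi$ is large whenever $b_0>0$. We take $y_0:=\mathrm e^{b_1}$ and $D:=\log x$.

*Small primes.* For $1\le i\le b_0$, let $n_i$ be the number of $t_j$ in $]b_0-i,b_0-i+1]$, and retain $\min(n_i,i)$ of them. Let $\mathcal A_0$ be the corresponding part of $\mathcal A(b_0)$. It has $k=N_{b_0}-J$ elements, where
$$J:=\sum_i(n_i-i)^+.$$
The functional $J$ is increasing, and $\mathbb E3^J\ll1$ by independence of the $n_i$. The product $m_0$ of the retained primes satisfies $\log m_0\ll \mathrm e^{b_0}\sum_i i\,\mathrm e^{-i}$ if $b_0>0$, and $m_0=1$ otherwise. Thus $m_0\le \mathrm e^{\xi/4}$ provided $L$ is large.

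*Large primes.* Partition $]y_0,D]$ into intervals $I$ such that $|I|\asymp\eta/a^2$ and $|I|\le\eta/a^2$ for all $a\in I$. The prime number theorem in short intervals (see [8] and [9; ch. 10]) states that
$$\sum_{y<p\le y+h}\log p=h+O(h/\log y)\qquad(y^{2/3}\le h\le y).$$
It applies here because $y_0\ge \mathrm e^{L-1}(\xi+1)$, and gives
$$\sum_{\log p\in I}\frac1p=\int_I\Big\{1+O\Big(\frac1a\Big)\Big\}\frac{\mathrm da}a.$$

In view of (2.10), we may therefore construct $\mathcal G$ as a union $\mathcal G'\cup\mathcal G''$, independent of $\mathcal A_0$, with two properties. The points of $\mathcal G'$ are matched injectively with elements of $\mathcal A(T^*)$ lying in the same intervals $I$. The process $\mathcal G''$ is Poisson, has bounded total intensity, and is independent of $\mathcal A(T^*)$.

The event
$$\sum_{a\in\mathcal A(T^*),\ a>y_0}a^{-2}\le\tfrac12$$
is decreasing and has probability at least $\frac12$. On this event, the matching moves points by at most $\eta/2$ in total. Harris' inequality and the bound $\mathbb P(\mathcal G''=\varnothing)\gg1$ now give
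$$\mathbb P\big(\mathcal A(T^*)\text{ is $\eta$-free}\big)\ll\mathbb P\big(\mathcal A_0\cup\mathcal G\text{ is $\tfrac12\eta$-free}\big).\tag{2.11}$$

Condition on the $t_j\le b_0$. We may assume that $\mathcal A_0$ has no repeated element, since otherwise the last event is impossible. Let $f_0$ be the density of $\zeta+\sum_{a\in\mathcal A_0}\varepsilon_aa$, where $\zeta$ is uniform on $[-\eta/2,\eta/2]$, the $\varepsilon_a$ are uniform on $\{-1,0,1\}$, and all are independent.

The $3^k$ signed sums of $\mathcal A_0$ are logarithms of distinct rationals. If $k\ge1$, they differ by at least $1/(2m_0^2)\ge\eta$. Hence $\|f_0\|_2^2=3^{-k}/\eta$. Since $3^k\le m_0^2\le \mathrm e^{\xi/2}$, we may apply the real case of Lemma 2.2 with
$$X:=y_03^{-k}\mathrm e^\xi\ge1,\qquad v\le1,\qquad\tau:=T-b_1.$$
If $\mathcal A_0\cup\mathcal G$ is $\frac12\eta$-free, then $f_{j-1}(a_j)=0$ whenever $y_j\le D$. As $\log(10X)=\xi+W_{b_0}+\kappa J+O(1)$, Lemma 2.2 and (2.3) show that the right-hand side of (2.11) is
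$$\ll\mathbb E\big\{3^JU(T-b_0,\xi+W_{b_0})\big\}\ll\mathbb E\,U(T-b_0,\xi+W_{b_0}),$$
the last step being Harris' inequality.

Finally, Markov's inequality gives $\mathbb P(\xi+M_{b_0}\ge0)\ge\mathbb P(\kappa N_{b_0}\le\xi)\ge\frac12$. By the Markov property and Harris' inequality,
$$U(T,\xi)\ge\mathbb E\big\{\mathbf 1_{\xi+M_{b_0}\ge0}\,U(T-b_0,\xi+W_{b_0})\big\}\ge\tfrac12\,\mathbb E\,U(T-b_0,\xi+W_{b_0}).$$
Combining this with (2.1) and Lemma 2.1, we get $R(x,\eta)\ll x\Phi(T,\xi)$.

### 2.5. The lower bound

Keep $L,b_0,b_1$ as above and put $\tau:=\lfloor T\rfloor-L$. Consider three decreasing events:

- $\mathcal E_1$: we have $\sum_{t_j\le\tau}3^j\mathrm e^{-\lceil t_j\rceil}\le C\mathrm e^{\xi-L}$;
- $\mathcal E_2$: no $t_j$ lies in $]b_0,b_1]$;
- $\mathcal E_3$: the primes $p(t_j)$ with $t_j\le b_0$ are distinct, and their product is at most $\mathrm e^{\xi/4}$.

Requiring $t_1>L$ and applying Lemma 2.1 to the shifted process, we see that $\mathbb P(\mathcal E_1)\gg\Phi(T,\xi)$. Plainly $\mathbb P(\mathcal E_2)\ge \mathrm e^{-2L}$. The first condition in $\mathcal E_3$ has probability at least $\prod_p(1+1/p)\mathrm e^{-1/p}>0$, and the second has probability at least $\frac12$ by Markov's inequality. So Harris' inequality yields
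$$\mathbb P(\mathcal E_1\cap\mathcal E_2\cap\mathcal E_3)\gg\Phi(T,\xi).$$

Condition on the points in $[0,b_0]$ and on the number of points in each later interval $]i-1,i]$, and suppose that the three events hold. Then $\mathcal A(b_0)$ is $\eta$-free, because $\log(d'/d)\ge1/(2d)$ for integers $d<d'$.

The remaining points are independent and uniform in their respective unit intervals. Label them interval by interval. For a point $t$ uniform in $]i-1,i]$ with $i>b_1$, we have $p(t)\ge\eta^{-2}$. By the Brun–Titchmarsh inequality, $\log p(t)$ falls in any prescribed interval of length $2\eta$ with probability $\ll\eta\,\mathrm e^{-i}$.

Classify signed sums according to their last non-zero coefficient. The conditional probability that $\mathcal A(\tau)$ is not $\eta$-free is then
$$\ll\eta\sum_{t_j\le\tau}3^j\mathrm e^{-\lceil t_j\rceil}\le C\mathrm e^{-L},$$
with an implied constant independent of $L$. For large $L$, it is at most $\frac12$.

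The sum of the elements of $\mathcal A(\tau)$ has expectation $\ll \mathrm e^{-L}\log x$. It is therefore at most $\frac13\log x$ with probability at least $\frac12$. A last application of Harris' inequality and (2.2) give $R(x,\eta)\gg x\Phi(T,\xi)$. This proves (1.3), and hence (1.2).

### 2.6. The case $\eta\ge1$

The elements of $\mathcal D$ now have no prime factor $\le \mathrm e^\eta$. Use only the primes $p>\mathrm e^\eta$ in the definitions of $p(t)$ and $T^*$, and divide all logarithms by $\eta$. The threshold becomes $1$, and we have $(\log p(t))/\eta\asymp \mathrm e^t$ and $\mathrm e^{T^*}\asymp w$. Accordingly, the factor $x$ in (2.1) and (2.2) becomes $x/\eta$.

If $w$ is large, §§2.4 and 2.5 apply unchanged with $\xi=0$, $T=\log w$ and $D=w$. They give $R(x,\eta)\asymp(x/\eta)\Phi(\log w,0)$, which is (1.4). If $w$ is bounded, the upper bound follows from the modified form of (2.1), and the primes in $]\sqrt x,x]$ provide the lower bound. ∎

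## 3. Proof of Theorem 1.2

Both probabilities are positive, so we may assume that $n$ is large. Put $T:=\log n$ and, for a finite set $A$ of positive integers, $\varpi(A):=\prod_{k\in A}1/k$.

Let $H_n$ be the sum of $\varpi(A)$ over all $0$-free sets $A\subset[1,n]$, that is, over sets with distinct subset sums. Let $H_n^-$ be the same sum restricted to those $1$-free sets whose elements have sum less than $n/2$. We first show that
$$n\Phi(T,0)\ll H_n^-\le H_n\ll n\Phi(T,0).\tag{3.1}$$

Let $\mathcal A$ be the multiset in which each $k\le n$ has an independent Poisson multiplicity of mean $1/k$. Then $H_n\asymp n\,\mathbb P(\mathcal A\text{ is $0$-free})$.

Take $y_0:=100$ and $D:=n$, and round the points of $\mathcal G$ to the nearest integer. The resulting intensity at $k\ge1$ is at most
$$\log\frac{k+1/2}{k-1/2}=\frac1k+O\Big(\frac1{k^3}\Big).$$
By (2.10), the rounded process is thus the union of a part of $\mathcal A$ and an independent Poisson process of bounded total intensity. It is therefore $0$-free with probability $\gg H_n/n$.

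Apply the integral case of Lemma 2.2 with $f_0:=\mathbf 1_{]-1/2,1/2[}$ and $X:=100$. If $f_{j-1}(a_j)>0$, then $\bar a_j$ is a signed sum of $\bar a_1,\dots,\bar a_{j-1}$. Hence $H_n/n\ll U(T,0)\ll\Phi(T,0)$, by (2.3) and Lemma 2.1.

For the lower bound, repeat §2.5 with $\eta=1$, $\xi=0$ and $b_0=0$. Replace $\log p(t)$ by the least integer $k(t)$ such that $\sum_{k\le k(t)}1/k\ge t$, and $\log x$ by $n$. We have $k(t)\asymp \mathrm e^t$. If $t$ is uniform in $]i-1,i]$, then $k(t)$ lies in a prescribed interval of length $2$ with probability $\ll \mathrm e^{-i}$. This gives $H_n^-\gg n\Phi(T,0)$ and proves (3.1).

*Assertion (i).* For $A\subset[2,n]$, we have
$$\mathbb P\big(A_n=A\cup\{1\}\big)=\frac1n\prod_{k\in A}\frac1{k-1}.$$
The $j$th smallest element of a $0$-free set is at least $(2^j-1)/j$. For such sets, the right-hand side is thus $\asymp\varpi(A)/n$. Moreover, $A\cup\{1\}$ is $0$-free whenever $A$ is $1$-free. The required probability is therefore $\gg H_n^-/n$ and $\ll H_n/n$.

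*Assertion (ii).* By Cauchy's formula, the required probability is the sum of $\varpi(A)$ over the $0$-free sets $A$ whose elements have sum $n$. For such a set,
$$n\,\varpi(A)=\sum_{k\in A}\varpi(A\smallsetminus\{k\}),$$
and $A\smallsetminus\{k\}$ determines $k$. So the probability is at most $H_n/n$. Conversely, a $0$-free set with sum $\sigma<n/2$ remains $0$-free when $n-\sigma$ is adjoined. So the probability is at least $H_n^-/n$.

Both assertions now follow from (3.1), since $\Phi(T,0)\asymp n^{-\beta}(\log n)^{-3/2}$. ∎
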